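\documentclass[twoside]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\L}{\mathbf{L}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Sym}{\operatorname{Sym}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[equation]{Remark}

\begin{document}

\title[Motives of isogenous cubic fourfolds]{The transcendental motive of a cubic fourfold is an isogeny invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

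\begin{abstract}
In this note we show that every Hodge isometry between the rational transcendental lattices of two smooth cubic fourfolds lifts to an isomorphism of their transcendental Chow motives. It follows that the motives of a cubic fourfold $X$ and of its Fano variety of lines $F(X)$ are determined, as algebras, by the ring $H^*(X,\Q)$ with its Hodge structure. Then we extend the isomorphism $h_2^{tr}(F(X))(1)\simeq t(X)$ of Bolognesi and Pedrini to every projective fourfold of $K3^{[2]}$-type isogenous to $F(X)$. The main step is a proof of the nilpotence conjecture for a very general cubic fourfold. Finally we prove that $h(X)$ is of abelian type whenever the transcendental lattice of $X$ has complex multiplication by $\sqrt{-3}$.
\end{abstract}

\maketitle

\section{Introduction}

Unless another field is named, varieties are complex. Cubic fourfolds are always smooth. One expects the Chow motive of a cubic fourfold to depend only on its Hodge structure. Besides the Hodge conjecture, the obstacle is that a correspondence which is invertible in cohomology is not known to be invertible modulo rational equivalence. Kimura's conjecture on finite dimensionality \cite{Ki} would remove this obstacle, but it is open for cubic fourfolds.

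We write $A^i(Y)=CH^i(Y)\otimes\Q$, and $\sM_{rat}(\C)$ for the category of Chow motives with rational coefficients. We use the contravariant convention, so that the small diagonal makes $h(Y)$ an algebra. As in \cite{BP}, $\L$ is the Lefschetz motive, $M(r)=M\otimes\L^r$, and $\Mot(Y)$ is the pseudo-abelian tensor subcategory generated by $h(Y)$ and the powers $\L^r$, $r\in\mathbf Z$. An isomorphism between motives defined by symmetric projectors is {\it orthogonal} if its inverse is its transpose. An orthogonal isomorphism of algebras $h(Y)\simeq h(Y')$ is an isomorphism of {\it Frobenius algebras} in the sense of \cite{FV1}.

Let $X$ be a cubic fourfold with hyperplane class $\gamma$. Its primitive motive $h(X)_{prim}$ is defined by the projector
$$\pi_{prim}=\Delta_X-\frac13\sum_{0\le i\le4}\gamma^{4-i}\times\gamma^i .$$
The cycle map identifies $A^2(X)$ with the space of Hodge classes in $H^4(X,\Q)$, see \cite{BS}. Let $\rho_2$ be its dimension and let $T(X)\subset H^4(X,\Q)$ be its orthogonal complement. If $\{D_i\}$ and $\{D_i^*\}$ are dual bases of $A^2(X)_{prim}$, the projector $\pi_{prim}-\sum D_i\times D_i^*$ defines the {\it transcendental motive} $t(X)$ of \cite{BP}, and
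\begin{equation}\label{CK}
h(X)=\un\oplus\L\oplus(\L^2)^{\oplus\rho_2}\oplus t(X)\oplus\L^3\oplus\L^4 .
\end{equation}
For a projective hyperk\"ahler variety $M$ we write $T(M)\subset H^2(M,\Q)$ for the transcendental part, with the Beauville--Bogomolov form $q$. Two cubic fourfolds, or two projective fourfolds of $K3^{[2]}$-type, are {\it isogenous} if there is a Hodge isometry between their spaces $T$.

Bolognesi and Pedrini \cite[Thms. 1.2, 1.3]{BP} proved that $h_2^{tr}(F)(1)\simeq t(X)$ and $\Mot(F)=\Mot(X)$, where $F=F(X)$ is the Fano variety of lines. They also proved that $t_2(S)(1)\simeq t(X)$ if $F\simeq S^{[2]}$ for a K3 surface $S$. B\"ulles \cite{Bull} extended the last result to cubics with an associated twisted K3 surface. Isogenous K3 surfaces have isomorphic motives, by Huybrechts \cite{Huy2}, and even isomorphic Frobenius algebras, by Fu and Vial \cite{FV1}.

For two cubic fourfolds, Fu and Vial \cite{FV2} obtained an isomorphism of Frobenius algebras assuming that the Kuznetsov components are equivalent. This assumption is much stronger than isogeny. A cubic has only finitely many such partners, and a very general cubic has none but itself \cite{Huy1}. On the other hand every isogeny class is dense in the moduli space, since rational isometries are dense in the real orthogonal group. In Sections 3 and 4 we prove the following result, which has no further hypothesis.

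\begin{thm}\label{main}
Let $X$ and $X'$ be cubic fourfolds. Every Hodge isometry $T(X)\to T(X')$ is induced by an orthogonal isomorphism
$$t(X)\simeq t(X')$$
in $\sM_{rat}(\C)$. Moreover the following are equivalent:\par
(i) $X$ and $X'$ are isogenous;\par
(ii) $H^*(X,\Q)\simeq H^*(X',\Q)$ as graded rings with Hodge structures;\par
(iii) $h(X)\simeq h(X')$ as algebras;\par
(iv) $h(F(X))\simeq h(F(X'))$ as algebras.\par
\noindent Every isomorphism as in (ii) lifts to one as in (iii). In (iii) and (iv) one can choose isomorphisms of Frobenius algebras.
\end{thm}

In particular isogenous cubics have isomorphic rings $A^*(X^m)$ and $A^*(F(X)^m)$, for all $m$. We also show that in the theorem of Bolognesi and Pedrini the Fano variety can be replaced by any member of its isogeny class.

\begin{thm}\label{hk}
Let $X$ be a cubic fourfold and let $M$ be a projective fourfold of $K3^{[2]}$-type isogenous to $F(X)$. Then $h(M)\simeq h(F(X))$. Hence $M$ has a Chow--K\"unneth decomposition such that
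$$h_2^{tr}(M)(1)\simeq t(X),$$
and $\Mot(M)=\Mot(X)$.
\end{thm}

This proves \cite[Conj. 5.1]{Fl} for the isogeny class of every Fano variety of lines. The cycles we start from are due to Markman \cite{Mar}, who showed that rational Hodge isometries between varieties of $K3^{[n]}$-type are algebraic. Maulik, Shen and Yin \cite{MSY} deduced multiplicative isomorphisms of {\it homological} motives, and lifted some of them to Chow motives assuming conjectural Franchetta properties. Our contribution is the unconditional passage to rational equivalence. It rests on the next theorem, proved in Section 2.

\begin{thm}\label{nil}
(i) Let $X$ be a very general cubic fourfold and let $Y$ be $X$, $X\times X$ or $F(X)$. Every element of $A^*(Y\times Y)_{hom}$ is nilpotent for the composition of correspondences.\par
(ii) Let $Y$ be a very general complete intersection in a projective space, of dimension $n>0$ and with non-zero primitive cohomology. Every element of $A^n(Y\times Y)_{hom}$ is nilpotent.
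\end{thm}

Voisin's method of spreading out cycles \cite{Vois3}, and the Franchetta theorems of Fu, Laterveer and Vial \cite{FLV1,FLV2}, control the cycles defined over the function field of the parameter space. The cycles attached to isogenies are defined only over finite extensions of this field, of unbounded degree. We observe that a theorem of Bergman and Isaacs \cite{BI}, on finite groups acting on rings, gives nilpotence over all these extensions.

In Section 5 we apply Theorem \ref{main} to cubics with complex multiplication. We obtain a dense union of $10$-dimensional families of cubic fourfolds whose motives are of abelian type. We do not prove Kimura's conjecture for all cubic fourfolds, and we do not treat arbitrary isomorphisms of unpolarized Hodge structures, see Remark \ref{open}.

\section{The motive of a very general cubic fourfold}

In this section we prove Theorem \ref{nil}. Let $B\subset\P^{55}$ be the space of smooth cubic fourfolds. A cycle on a product of copies of $X$ and $F(X)$ is {\it generically defined} if it is the restriction of a cycle on the corresponding family over $B$. We will use three known results.

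\begin{thm}[{\cite[Thm. 1.10]{FLV1}, \cite[Thm. 2]{FLV2}}]\label{franchetta}
A generically defined cycle on $F(X)\times F(X)$, or on $X^m$ with $m\le4$, vanishes in $A^*$ if it is homologically trivial.
\end{thm}

\begin{thm}[\cite{BI}]\label{bergman}
Let a finite group $G$ act by automorphisms on an associative $\Q$-algebra $R$, not required to have a unit. If $R^G=0$ then $R^N=0$ for some $N$.
\end{thm}

\begin{thm}[\cite{Voe,Vois1}]\label{smash}
If a cycle $Z$ with rational coefficients on a smooth projective variety is algebraically trivial, then its external power $Z^{\times N}$ vanishes for some $N$.
\end{thm}

The last statement also holds for cycles of mixed degree, by expanding the power. If $Z$ is a self-correspondence, its $N$-th power under composition is the image of $Z^{\times N}$ by a pull-back followed by a push-forward. Hence algebraically trivial self-correspondences are nilpotent.

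\begin{prop}\label{descent}
Let $K$ be a subfield of $\C$ and let $Y$ be a smooth projective geometrically connected variety over $K$, of dimension $n$. Assume that the cycle map
$$A^*(Y\times_KY)\to H^*(Y_\C\times Y_\C,\Q)$$
is injective. Then every element of $A^*(Y_\C\times Y_\C)_{hom}$ is nilpotent. The same holds with $A^n$ in place of $A^*$ in both the hypothesis and the conclusion.
\end{prop}

\begin{proof}
Let $L\subset\C$ be a finite Galois extension of $K$, with group $G$. This group acts by automorphisms on the ring of correspondences $A^*(Y_L\times_LY_L)$. As the coefficients are rational, the ring of invariants is $A^*(Y\times_KY)$. Homological triviality can be tested in $\ell$-adic cohomology, so the ideal $R_L$ of homologically trivial correspondences is stable under $G$. The hypothesis says that $R_L^G=0$. By Theorem \ref{bergman}, $R_L$ is nilpotent. Therefore every homologically trivial correspondence defined over the algebraic closure $\bar K\subset\C$ is nilpotent.

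Now let $\Gamma\in A^*(Y_\C\times Y_\C)_{hom}$. It is defined over a finitely generated extension of $\bar K$. So it is a member of a family of cycles parametrized by a smooth connected $\bar K$-variety. Let $\Gamma_0$ be the member over a $\bar K$-point. Then $\Gamma-\Gamma_0$ is algebraically trivial, hence $\Gamma_0$ is homologically trivial and $\Gamma_0^N=0$ for some $N$. Algebraically trivial correspondences form a two-sided ideal, so $\Gamma^N$ is algebraically trivial. By Theorem \ref{smash} it is nilpotent.

The same proof applies to the subring $A^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
{\bf (i)} Take a point of $B(\C)$ which lies on no proper closed subset defined over $\Q$. It gives an embedding of $K=\Q(B)$ in $\C$, and the corresponding variety $Y$ is the base change of the generic fibre $Y_K$. A cycle on $Y_K\times Y_K$ extends to the whole family by taking closures. Hence its image in $A^*(Y\times Y)$ is generically defined. Extension of the ground field is injective on $A^*$. By Theorem \ref{franchetta}, the hypothesis of Proposition \ref{descent} holds.

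{\bf (ii)} We check the hypothesis for $A^n$ by the argument of \cite{Vois3}. Let $\sY\to U$ be the family of smooth complete intersections of the given multidegree in $\P^m$, with $U$ open in the vector space of systems of equations. Two distinct points impose independent conditions on each equation. Thus the complement of the diagonal in $\sY\times_U\sY$ is open in a vector bundle over $(\P^m\times\P^m)-\Delta$. By the localization sequence, $A^n(Y_K\times Y_K)$ is spanned by $\Delta$ and the classes $\gamma^i\times\gamma^{n-i}$, where $K=\Q(U)$ and $\gamma$ is the hyperplane class. These are linearly independent in cohomology, because the primitive cohomology is non-zero.
\end{proof}

The indecomposability in the next statement was obtained in \cite[Prop. 3.6]{BP} assuming that $h(X)$ is finite dimensional.

\begin{cor}
If $X$ is a very general cubic fourfold, then $\End(t(X))$ is a local ring with residue field $\Q$. In particular $t(X)$ is indecomposable.
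\end{cor}

\begin{proof}
For very general $X$ the Hodge structure $T(X)$ has only scalar endomorphisms \cite{Vois2}. The kernel of $\End(t(X))\to\Q$ is a nil ideal by Theorem \ref{nil}.
\end{proof}

\section{Isogenous cubic fourfolds}

In this section we prove Theorem \ref{main}, except for the assertions on (iv). We deform a pair of isogenous cubics to a pair whose members are both very general, apply Theorem \ref{nil}, and specialize back.

Let $F=F(X)$, let $g\in A^1(F)$ be the Pl\"ucker class and let $P\in A^3(X\times F)$ be the universal line. By \cite{BD}, $F$ is of $K3^{[2]}$-type and $q(g)=6$. Moreover $P$ induces an isomorphism of Hodge structures, up to twist,
$$\alpha:H^4(X,\Q)_{prim}\to g^\perp\subset H^2(F,\Q),\qquad q(\alpha x,\alpha y)=-x\cdot y.$$
For classes $x_i\in H^2(F,\Q)$ we have the Fujiki relation
\begin{equation}\label{fujiki}
\int_Fx_1x_2x_3x_4=q_{12}q_{34}+q_{13}q_{24}+q_{14}q_{23},\qquad q_{ij}=q(x_i,x_j).
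\end{equation}
It gives $\int_Fg^2\,\alpha(x)\,\alpha(y)=-6\,x\cdot y$. So the inverse of $\alpha$ is $z\mapsto-\frac16\,{}^t\alpha(g^2z)$, and it is algebraic.

\begin{thm}[\cite{Mar,MSY}]\label{markman}
Let $M$ and $M'$ be projective fourfolds of $K3^{[2]}$-type and let $\psi:H^2(M,\Q)\to H^2(M',\Q)$ be a Hodge isometry.\par
(i) The map $\psi$ is induced by an algebraic correspondence.\par
(ii) The homological motives of $M$ and $M'$ are isomorphic.\par
(iii) If $M$ has Picard number one, there are mutually inverse correspondences, of mixed degree, in $A^*(M\times M')$ and $A^*(M'\times M)$.
\end{thm}

Part (i) is the main theorem of \cite{Mar}, and (ii) is contained in \cite[Thm. 0.8]{MSY}. Part (iii) comes from the construction used in both papers. Markman factors $\pm\psi$ into parallel transport operators and cyclic isometries. In Picard number one all the intermediate manifolds are projective, and their K\"ahler cones are their positive cones. The steps of the first kind are then isomorphisms, and those of the second kind are given by twisted vector bundles on the products. These bundles induce equivalences of twisted derived categories \cite{KK}, and hence mutually inverse correspondences by Grothendieck--Riemann--Roch \cite[Sect. 1.2]{MSY}. Parts (ii) and (iii) are needed only for Theorem \ref{hk}.

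The following lemma is a standard specialization argument.

\begin{lm}\label{special}
Let $\sY$ and $\sY'$ be smooth projective families of fourfolds over a smooth quasi-projective variety $S$, with relative projectors $p$ and $p'$. Let $W\to S$ be a holomorphic map from a ball, and let $c_w\in H^8(Y_w\times Y'_w,\Q)$, $w\in W$, be a flat family of classes. Let $W^\circ$ be the set of $w$ such that $c_w$ is the class of an isomorphism $(Y_w,p_w)\to(Y'_w,p'_w)$ in $\sM_{rat}(\C)$. If $W^\circ$ is not meagre, then $W^\circ=W$. If $p$ and $p'$ are symmetric, the same holds for orthogonal isomorphisms.
\end{lm}

\begin{proof}
Consider the pairs of codimension $4$ cycles $(\Gamma,\Gamma')$ on $Y_s\times Y'_s$ and $Y'_s\times Y_s$, for all $s\in S$. They occur in countably many algebraic families, each with a smooth base proper over $S$. Such bases are obtained by resolving the components of fibre products of relative Hilbert schemes. The equations
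$$\Gamma=p'\Gamma p,\qquad\Gamma'=p\Gamma'p',\qquad\Gamma'\Gamma=p,\qquad\Gamma\Gamma'=p',$$
and $\Gamma'={}^t\Gamma$ in the orthogonal case, express the vanishing of finitely many relative cycles on a fibre. In each base they hold on a countable union of closed subvarieties $Z$, by \cite[Lemma 3.2]{Vois4}.

On the analytic space $Z\times_SW$ the condition $[\Gamma]=c_w$ is open and closed. This space is proper over $W$, so the locus where the condition holds has closed analytic image in $W$. Thus $W^\circ$ is a countable union of closed analytic subsets. If it is not meagre, one of these has an interior point and is therefore $W$.
\end{proof}

\begin{prop}\label{prim}
Let $X$ and $X'$ be cubic fourfolds. Every Hodge isometry $\varphi:H^4(X,\Q)_{prim}\to H^4(X',\Q)_{prim}$ is induced by an orthogonal isomorphism $u:h(X)_{prim}\to h(X')_{prim}$.
\end{prop}

\begin{proof}
Suppose first that the conclusion of Theorem \ref{nil}(i) holds for both $X$ and $X'$. Extend $\alpha'\varphi\alpha^{-1}$ to a Hodge isometry $H^2(F,\Q)\to H^2(F',\Q)$ by sending $g$ to $g'$. By Theorem \ref{markman}(i) it is algebraic. Hence $\varphi$ is induced by a morphism $a:h(X)_{prim}\to h(X')_{prim}$.

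Since $\varphi$ is an isometry, ${}^ta$ induces $\varphi^{-1}$. So ${}^ta\,a=1+\epsilon$ and $a\,{}^ta=1+\epsilon'$, with $\epsilon$ and $\epsilon'$ homologically trivial and therefore nilpotent. It follows that $a$ is an isomorphism. Put
$$u=a\,(1+\epsilon)^{-1/2},$$
where the binomial series is finite. Then $u$ is an isomorphism inducing $\varphi$. As ${}^t\epsilon=\epsilon$, we have ${}^tu\,u=1$.

In general, let $b,b'\in B$ be the points defining $X$ and $X'$, with contractible neighbourhoods $U$ and $U'$. Use $\varphi$ to identify the period domains of the two primitive cohomology groups with a single domain $D$. The period maps $U\to D$ and $U'\to D$ are submersions, by the local Torelli theorem. Hence $U\times_DU'$ is a complex manifold containing $(b,b')$, and its two projections are submersions. Let $W$ be a ball in it around $(b,b')$. The parallel transport $\varphi_w$ of $\varphi$ is a Hodge isometry for every $w\in W$.

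The projections $W\to B$ are open, so the inverse image of a proper closed subvariety of $B$ is nowhere dense. Therefore the first case applies to $(X_w,X'_w,\varphi_w)$ for all $w$ outside a meagre set. Lemma \ref{special}, with $S=B\times B$, gives the result at $(b,b')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, first part]
Let $\varphi:T(X)\to T(X')$ be a Hodge isometry. The quadratic spaces $H^4(X,\Q)_{prim}$ and $H^4(X',\Q)_{prim}$ are isometric. By Witt's theorem $\varphi$ extends to an isometry between them. The extension is a Hodge isometry, because the complements of $T(X)$ and $T(X')$ consist of Hodge classes. Let $u$ be the lift given by Proposition \ref{prim}. It carries dual bases of $A^2(X)_{prim}$ to dual bases of $A^2(X')_{prim}$, and
$$u\circ\Big(\sum D_i\times D_i^*\Big)\circ{}^tu=\sum u_*D_i\times u_*D_i^* .$$
Hence $u$ restricts to an orthogonal isomorphism $t(X)\simeq t(X')$ inducing $\varphi$.

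Next put $\Gamma=u+\frac13\sum\gamma^{4-i}\times\gamma'^i$. This is an orthogonal isomorphism $h(X)\to h(X')$. It satisfies $\Gamma_*\gamma^i=\gamma'^i$ and $(\Gamma\times\Gamma)_*\Delta_X=\Gamma\circ{}^t\Gamma=\Delta_{X'}$. We now argue as in \cite{FV2}. By a result of Diaz and of Fu--Laterveer--Vial, see \cite[Thm. 2.1]{FV2}, the decomposition of $h(X)$ by degree is multiplicative and the small diagonal is
$$\delta_X=\frac13\big(\Delta_{12}\,\gamma_3^4+\Delta_{13}\,\gamma_2^4+\Delta_{23}\,\gamma_1^4\big)+R(\gamma_1,\gamma_2,\gamma_3),$$
where the polynomial $R$ does not depend on $X$. Therefore
$$\Gamma\circ\delta_X\circ(\Gamma^{-1}\times\Gamma^{-1})=(\Gamma\times\Gamma\times\Gamma)_*\delta_X=\delta_{X'} .$$
So $\Gamma$ is an isomorphism of Frobenius algebras, and (i) implies (iii). Clearly (iii) implies (ii).

Let $\psi$ be an isomorphism as in (ii), and write $\psi(\gamma)=c\gamma'$ with $c\in\Q^*$. Multiplication by $c^{-i}$ on $h_{2i}(X')$ defines an algebra automorphism of $h(X')$. After composing with it we may assume $c=1$. Then $\psi$ preserves the degree map and restricts to a Hodge isometry on primitive cohomology. This gives (i), and the construction above lifts $\psi$.
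\end{proof}

\begin{rk}\label{open}
An isomorphism of Hodge structures need not be a rational multiple of an isometry. For instance it may multiply the form on $H^4(X,\Q)_{prim}$ by a number which is not a square. Such similarities are not known to be algebraic in general. If one assumes the Hodge conjecture for products of two cubic fourfolds, the proof of Proposition \ref{prim} lifts them to isomorphisms of Chow motives, without Kimura's conjecture.
\end{rk}

\section{The Fano variety of lines}

In this section we complete the proof of Theorem \ref{main} and prove Theorem \ref{hk}. We first lift the Fujiki relation to Chow motives. Put
$$H=h(X)_{prim}(-1),\qquad Q=H\oplus\L .$$
The universal line defines a morphism $\alpha:H\to h(F)$, and we set $\theta=(\alpha,g):Q\to h(F)$. Let $q:Q\otimes Q\to\L^2$ be the orthogonal sum of minus the intersection form on $H$ and of the form $6$ on $\L$. Then $\theta$ identifies the cohomology of $(Q,q)$ with $(H^2(F,\Q),q)$.

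For morphisms $x:M_1\to h(F)$ and $y:M_2\to h(F)$ we write $x\cdot y:M_1\otimes M_2\to h(F)$ for their product. We write $\int:h(F)\to\L^4$ for the degree morphism. The pairing on $h(F)$ is perfect. Hence, if $e:N\to h(F)$ is a split epimorphism,
\begin{equation}\label{test}
\int x\cdot e=0\quad\Longrightarrow\quad x=0 .
\end{equation}
The use of Voisin's self-map in the next proof follows an idea of Shen and Vial \cite{SV}.

\begin{lm}\label{motfujiki}
For every cubic fourfold the following hold.\par
(i) The morphism $\sum\theta^k:\bigoplus_{0\le k\le4}Q^{\otimes k}\to h(F)$ is a split epimorphism.\par
(ii) We have $\int\theta^4=q_{12}q_{34}+q_{13}q_{24}+q_{14}q_{23}$, and $\int\theta^k=0$ for $k\ne4$.
\end{lm}

\begin{proof}
{\bf (i)} Let $N_0$ be the sum of the motives $H^{\otimes k}(j)$ with $0\le k\le2$, $j\ge0$ and $k+j\le4$. Let $e_0:N_0\to h(F)$ have components $\alpha^k\cdot g^j$. It is enough to show that $e_0$ is a split epimorphism. It is surjective in cohomology, since $H^4(F)=\Sym^2H^2(F)$ and $H^6(F)=g^2H^2(F)$.

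By (\ref{fujiki}) and Poincar\'e duality, the orthogonal group of $g^\perp$ acts on the ring $H^*(F,\Q)$ and preserves the degree map. So it fixes $[\Delta_F]$. This group is reductive, hence $[\Delta_F]$ is the image of an invariant class in $H^8(N_0\otimes N_0)$. By the first fundamental theorem of invariant theory, such a class is a linear combination of permuted tensor products of copies of $[\pi_{prim}]$. It is thus the class of a generically defined morphism $\kappa:\L^4\to N_0\otimes N_0$. Theorem \ref{franchetta} gives $(e_0\otimes e_0)\kappa=\Delta_F$ in $A^4(F\times F)$. By duality, the identity of $h(F)$ factors through $e_0$.

{\bf (ii)} The components of the morphisms in the statement are, up to permutations, the morphisms
$$I_{k,j}=\int\alpha^k\cdot g^j ,$$
which are generically defined cycles on $X^k$. The required identities hold in cohomology. By Theorem \ref{franchetta} they hold for the components with $k\le4$. It remains to show that $I_{k,j}=0$ for $k\ge5$.

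By (\ref{fujiki}) the morphism $x=\alpha^2\cdot g-\frac1{18}\,q\,g^3:H^{\otimes2}(1)\to h(F)$ is homologically trivial. The components of $\int x\cdot e_0$ are generically defined cycles on $X^m$ with $m\le4$, so they vanish. Then $x=0$ by (\ref{test}). Hence $I_{k,j}=\frac1{18}\,q\otimes I_{k-2,j+2}$ for $k\ge2$ and $j\ge1$. By induction on $k$ we get $I_{k,j}=0$ whenever $j\ge1$ and $k+j>4$.

For $j=0$ we may assume, by specialization, that $X$ is very general. Let $\phi:F\dashrightarrow F$ be Voisin's map, which has degree $16$, see \cite{Vois2}. For the generic line $l$, the cycle $2l+\phi(l)$ is a plane section of $X$. Choose a smooth projective $\tilde F$ and a birational morphism $\tau:\tilde F\to F$ such that $\tilde\phi=\phi\circ\tau$ is a morphism. The cycle
$$Z=\tilde\phi^*P+2\tau^*P-\gamma^3\times\tilde F\ \in A^3(X\times\tilde F)$$
vanishes over the generic point of $\tilde F$.

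For every finitely generated extension $L$ of $\C$ we have $A^i(X_L)=\Q\gamma^i$ for $i\le2$. Indeed, over $\bar L$ these groups inject into cohomology \cite{BS}, the algebraic classes over $\bar L$ and over $\C$ are the same, and $\rho_2=1$. Consider a component of a representative of $Z$ which dominates a subvariety $Y\subset\tilde F$ of codimension $r\ge1$. It is equivalent to a multiple of $\gamma^{3-r}\times Y$, modulo cycles lying over smaller subvarieties. By induction $Z$ is a combination of such products, so $Z\circ\pi_{prim}=0$. This means that $\tilde\phi^*\alpha=-2\tau^*\alpha$. By the projection formula
$$16\,I_{k,0}=\int_{\tilde F}(\tilde\phi^*\alpha)^k=(-2)^kI_{k,0},$$
and $I_{k,0}=0$ for $k\ne4$.
\end{proof}

\begin{prop}\label{fano}
Let $F$ and $F'$ be the Fano varieties of lines of two cubic fourfolds $X$ and $X'$. Every Hodge isometry $\psi:H^2(F,\Q)\to H^2(F',\Q)$ is induced by an isomorphism of Frobenius algebras $h(F)\simeq h(F')$.
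\end{prop}

\begin{proof}
The motive $Q$ is the orthogonal sum of $t(X)(-1)$ and $\NS(F)_\Q\otimes\L$, and similarly for $Q'$. By the first assertion of Theorem \ref{main}, $\psi$ lifts to an isomorphism $Q\to Q'$ compatible with $q$ and $q'$. It induces an isomorphism $U:N\to N'$, where $N=\bigoplus_{k\le4}Q^{\otimes k}$.

Let $e:N\to h(F)$ and $e':N'\to h(F')$ be the split epimorphisms of Lemma \ref{motfujiki}(i), and put $f=e'U$. By Lemma \ref{motfujiki}(ii),
\begin{equation}\label{forms}
\int f\cdot f=\int e\cdot e,\qquad\int f\cdot f\cdot f=\int e\cdot e\cdot e .
\end{equation}
Choose a section $s$ of $e$ and put $\Phi=fs$. We have
$$\int\big(f(1-se)\big)\cdot f=\int\big(e(1-se)\big)\cdot e=0,$$
so $\Phi e=f$ by (\ref{test}). Exchanging $e$ and $f$ gives $\Phi'$ with $\Phi'f=e$. Since $e$ and $f$ are split epimorphisms, $\Phi'$ is the inverse of $\Phi$.

By (\ref{forms}), $\Phi$ preserves the bilinear and the trilinear intersection forms. The first is perfect, so together they determine the product. The summand $k=0$ shows that $\Phi$ preserves the unit, and the summand $k=1$ shows that it induces $\psi$.
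\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
If $X$ and $X'$ are isogenous, the Abel--Jacobi maps and Witt's theorem give a Hodge isometry $H^2(F,\Q)\to H^2(F',\Q)$. So Proposition \ref{fano} gives (iv).

Conversely, let $\psi$ be the map on $H^2$ induced by an isomorphism as in (iv). By (\ref{fujiki}) the polynomials $q'(\psi x)^2$ and $q(x)^2$ are proportional. Hence $q'(\psi x)=\lambda q(x)$ with $\lambda\in\Q^*$. The two forms have the same discriminant and the odd rank $23$, so $\lambda$ is a square. A rational multiple of $\psi$ is then a Hodge isometry, and (i) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hk}]
Put $F=F(X)$. By Witt's theorem $\NS(M)_\Q$ is isometric to $\NS(F)_\Q$. So the quadric $q=6$ in $\NS(M)_\Q$ has a rational point, and its rational points are dense among its real points. Thus there is an ample class $a\in\NS(M)_\Q$ with $q(a)=6$. By Witt's theorem again, there is a Hodge isometry $\psi:H^2(F,\Q)\to H^2(M,\Q)$ with $\psi(g)=a$.

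The polarized deformations of $M$ are unobstructed and satisfy the local Torelli theorem. Hence an open subset of a Hilbert scheme gives a smooth projective family containing $M$, whose period map to the domain of $a^\perp$ is a submersion. As in the proof of Proposition \ref{prim}, we obtain a ball $W$ of deformations $(X_w,M_w,\psi_w)$ of $(X,M,\psi)$ such that $W\to B$ is open.

For $w$ outside a meagre set, $F_w=F(X_w)$ has Picard number one and $A^*(F_w\times F_w)_{hom}$ is a nil ideal, by Theorem \ref{nil}. Conjugation by the correspondences of Theorem \ref{markman}(iii) shows that $A^*(M_w\times M_w)_{hom}$ is a nil ideal as well. Lift the isomorphism of Theorem \ref{markman}(ii) and its inverse to morphisms of Chow motives. Both composites differ from the identity by nilpotent elements, so $h(F_w)\simeq h(M_w)$. There are only countably many flat families of rational classes over $W$. One of them is therefore the class of an isomorphism on a set which is not meagre. By Lemma \ref{special}, $h(F)\simeq h(M)$.

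By \cite[Thm. 3]{FLV2} we now have
$$h(M)\simeq h(F)\simeq\bigoplus_{0\le i\le4}\L^i\oplus H\oplus H(1)\oplus H(2)\oplus\Sym^2H .$$
Each summand has cohomology in a single degree. This gives a Chow--K\"unneth decomposition with $h_2(M)=\L\oplus H=\L^{\oplus\rho_2}\oplus t(X)(-1)$. Together with (\ref{CK}) it also gives $\Mot(M)=\Mot(X)$.
\end{proof}

\section{Cubic fourfolds with complex multiplication}

A cubic fourfold is {\it cyclic} if it has an equation $f(x_0,\dots,x_4)+x_5^3=0$. Laterveer \cite{Lat} proved that its motive is of abelian type, and hence finite dimensional. In this section we replace the existence of an automorphism by a condition on the rational Hodge structure. We denote by $\sC$ the moduli space of cubic fourfolds and by $\sC_d$ the Hassett divisors. One-dimensional families with motives of abelian type were found in every $\sC_d$ in \cite{ABLP}.

\begin{thm}\label{cm}
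Let $X$ be a cubic fourfold such that the endomorphism algebra of the Hodge structure $T(X)$ contains $E=\Q(\sqrt{-3})$. Then $h(X)$ is of abelian type. So is the motive of every projective fourfold of $K3^{[2]}$-type isogenous to $F(X)$.
\end{thm}

\begin{proof}
Let $\omega\in E$ be a primitive cube root of unity. By \cite{Za}, the endomorphism algebra of $T(X)$ is a field, embedded in $\C$ by its action on $H^{3,1}(X)$, and taking adjoints corresponds to complex conjugation. So $T(X)$ is a Hermitian space over $E$ whose associated quadratic form is the intersection form. We normalize the action so that $\omega$ acts as $\omega$ on $H^{3,1}(X)$.

Let $V$ be the primitive cohomology of a cyclic cubic $X_0$. The covering automorphism, normalized in the same way, makes $V$ a Hermitian space over $E$ of signature $(10,1)$. The periods of the cyclic cubics near $X_0$ fill a non-empty open subset $\Omega$ of the $10$-dimensional ball $\mathbf B$ of negative lines in the $\omega$-eigenspace of $V_\C$, see \cite{ACT}.

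As a quadratic space $T(X)$ embeds in $V$. It then embeds as a Hermitian space, by the following classical argument of Jacobson. Choose a non-isotropic $x\in T(X)$ and a vector $y\in V$ with the same square. The Hermitian lines $Ex$ and $Ey$ are isometric. By Witt's theorem $(Ex)^\perp\subset T(X)$ embeds in $(Ey)^\perp\subset V$ as a quadratic space, and we proceed by induction.

Under such an embedding $H^{3,1}(X)$ becomes a point of $\mathbf B$. The rational points of the unitary group of $V$ are dense in $U(10,1)$, which acts transitively on $\mathbf B$. So we can choose the embedding in such a way that this point lies in $\Omega$. The corresponding cyclic cubic $X'$ is isogenous to $X$, because $T(X')$ is the smallest rational subspace of $V$ whose complexification contains the period. The result follows from \cite{Lat} and Theorems \ref{main} and \ref{hk}.
\end{proof}

\begin{cor}
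The cubic fourfolds with motive of abelian type include a union of $10$-dimensional families, dense in $\sC$ for the Euclidean topology, whose very general members are not special. In every non-empty divisor $\sC_d$ they include a dense union of $9$-dimensional families.
\end{cor}

\begin{proof}
Let $D$ be the period domain of $V$. The period map identifies the local deformation space of any cubic with an open subset of $D$. Theorem \ref{cm} applies to the cubics with period in a translate $\sigma\mathbf B$, where $\sigma$ is a rational isometry of $V$. These translates are dense in $D$. No non-zero rational vector is orthogonal to all of $\sigma\mathbf B$, so their very general points are not special.

A branch of $\sC_d$ is given by $D\cap\xi^\perp$, for some $\xi\in V$ of positive square. The intersection $\mathbf B\cap\xi^\perp$ is the ball of $(E\xi)^\perp$, which has dimension $9$. Its translates by the rational isometries fixing $\xi$ are dense in $D\cap\xi^\perp$.
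\end{proof}

\begin{thebibliography}{ABLP}

\bibitem[ACT]{ACT} D. Allcock, J. Carlson and D. Toledo, {\it The moduli space of cubic threefolds as a ball quotient}, Mem. Amer. Math. Soc. {\bf 209} (2011).

\bibitem[ABLP]{ABLP} H. Awada, M. Bolognesi, R. Laterveer and C. Pedrini, {\it K3 surfaces and cubic fourfolds with Abelian motive}, arXiv:2012.05969.

\bibitem[BD]{BD} A. Beauville and R. Donagi, {\it La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris {\bf 301} (1985), 703--706.

\bibitem[BI]{BI} G. M. Bergman and I. M. Isaacs, {\it Rings with fixed-point-free group actions}, Proc. London Math. Soc. (3) {\bf 27} (1973), 69--87.

\bibitem[BS]{BS} S. Bloch and V. Srinivas, {\it Remarks on correspondences and algebraic cycles}, Amer. J. Math. {\bf 105} (1983), 1235--1253.

\bibitem[BP]{BP} M. Bolognesi and C. Pedrini, {\it The transcendental motive of a cubic fourfold}, arXiv:1710.05753.

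\bibitem[Bull]{Bull} T.-H. B\"ulles, {\it Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. {\bf 161} (2020), 109--124.

\bibitem[Fl]{Fl} S. Floccari, {\it On the motive of O'Grady's six dimensional hyper-K\"ahler varieties}, arXiv:2203.16257.

\bibitem[FLV 1]{FLV1} L. Fu, R. Laterveer and C. Vial, {\it The generalized Franchetta conjecture for some hyper-K\"ahler varieties} (with an appendix joint with M. Shen), J. Math. Pures Appl. {\bf 130} (2019), 1--35.

\bibitem[FLV 2]{FLV2} L. Fu, R. Laterveer and C. Vial, {\it The generalized Franchetta conjecture for some hyper-K\"ahler varieties, II}, J. \'Ec. polytech. Math. {\bf 8} (2021); arXiv:2002.05490.

\bibitem[FV 1]{FV1} L. Fu and C. Vial, {\it A motivic global Torelli theorem for isogenous K3 surfaces}, Adv. Math. {\bf 383} (2021).

\bibitem[FV 2]{FV2} L. Fu and C. Vial, {\it Cubic fourfolds, Kuznetsov components and Chow motives}, Doc. Math. {\bf 28} (2023); arXiv:2009.13173.

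\bibitem[Huy 1]{Huy1} D. Huybrechts, {\it The K3 category of a cubic fourfold}, Compos. Math. {\bf 153} (2017), 586--620.

\bibitem[Huy 2]{Huy2} D. Huybrechts, {\it Motives of isogenous K3 surfaces}, Comment. Math. Helv. {\bf 94} (2019), 445--458.

\bibitem[KK]{KK} G. Kapustka and M. Kapustka, {\it Constructions of derived equivalent hyper-K\"ahler fourfolds}, arXiv:2312.14543.

\bibitem[Ki]{Ki} S.-I. Kimura, {\it Chow groups are finite dimensional, in some sense}, Math. Ann. {\bf 331} (2005), 173--201.

\bibitem[Lat]{Lat} R. Laterveer, {\it A family of cubic fourfolds with finite-dimensional motive}, J. Math. Soc. Japan {\bf 70} (2018), 1453--1473.

\bibitem[Mar]{Mar} E. Markman, {\it Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos. Math. {\bf 160} (2024); arXiv:2204.00516.

\bibitem[MSY]{MSY} D. Maulik, J. Shen and Q. Yin, {\it On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.

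\bibitem[SV]{SV} M. Shen and C. Vial, {\it The Fourier transform for certain hyperk\"ahler fourfolds}, Mem. Amer. Math. Soc. {\bf 240} (2016), no. 1139.

\bibitem[Voe]{Voe} V. Voevodsky, {\it A nilpotence theorem for cycles algebraically equivalent to zero}, Int. Math. Res. Not. (1995), no. 4, 187--198.

\bibitem[Vois 1]{Vois1} C. Voisin, {\it Remarks on zero-cycles of self-products of varieties}, in Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. {\bf 179}, Dekker (1996), 265--285.

\bibitem[Vois 2]{Vois2} C. Voisin, {\it Intrinsic pseudo-volume forms and K-correspondences}, The Fano Conference, Univ. Torino (2004), 761--792.

\bibitem[Vois 3]{Vois3} C. Voisin, {\it The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013), 449--475.

\bibitem[Vois 4]{Vois4} C. Voisin, {\it Chow rings, decomposition of the diagonal, and the topology of families}, Ann. of Math. Stud. {\bf 187}, Princeton (2014).

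\bibitem[Za]{Za} Y. Zarhin, {\it Hodge groups of K3 surfaces}, J. Reine Angew. Math. {\bf 341} (1983), 193--220.

\end{thebibliography}
\end{document}
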